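\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\IV}{\mathbb V}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Fluctuations of determinantal point processes on polarized manifolds for almost every weight}
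\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limiting variance of the linear statistics of the determinantal point process associated with high powers of an ample line bundle, in complex dimension at least two and for almost every smooth Hermitian metric. No symmetry, curvature condition or hypothesis on the droplet is imposed, and the test function may cross the boundary of the droplet. The limit is the Dirichlet energy, with respect to the equilibrium current, of the harmonic extension of the test function. We deduce a central limit theorem and a strong Szeg\H{o} theorem. In particular, the oscillations caused by disconnected droplets in dimension one are exceptional in higher dimension.
\end{abstract}

\section{Introduction}

An $N$-dimensional space of square-integrable sections over a measured space $(X,dv)$, with orthonormal basis $s_1,\dots,s_N$, defines the probability measure
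\begin{equation}\label{DPP}
\frac1{N!}\,\big|\det(s_i(x_j))_{i,j=1}^N\big|^2\,dv(x_1)\cdots dv(x_N)
\end{equation}
on $X^N$. This is a \emph{determinantal point process} in the sense of Macchi \cite{Mac75}, and one studies it through its \emph{linear statistics} $\NN[f]:=\sum_j f(x_j)$. For weighted polynomials over $\C$, the points accumulate as $N\to\infty$ on a compact set called the \emph{droplet}. For the Ginibre ensemble, Rider and Vir\'ag \cite{RV07} showed that the fluctuations of $\NN[f]$ are Gaussian, with variance the sum of an $H^1$-term on the droplet and an $H^{1/2}$-term on its boundary. This was extended to general potentials with a regular connected droplet by Ameur, Hedenmalm and Makarov \cite{AHM15} and by Lebl\'e and Serfaty \cite{LS18}. For disconnected droplets the result fails: an additional discrete Gaussian appears, which oscillates with $N$ \cite{ACC22,AC24}.

In this paper we consider the higher-dimensional processes of Berman \cite{Ber18}. Let $L$ be an ample line bundle over a compact connected complex manifold $X$ of dimension $n$. A \emph{weight} $\vp$ on $L$ is a Hermitian metric, written locally as $e^{-\vp}$, with curvature $dd^c\vp=\frac{i}{2\pi}\partial\bar\partial\vp$. Given a smooth weight $\vp$, of arbitrary curvature, and a volume form, write $\NN_p[f]$ for the linear statistics of the process \eqref{DPP} associated with $H^0(X,L^p)$ and the weight $p\vp$. The \emph{equilibrium weight} $\vp_e$ is the largest plurisubharmonic (psh) weight below $\vp$. It is of class $C^{1,1}$, and we set
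\[
D:=\{\vp_e=\vp\},\qquad \om_e:=dd^c\vp_e,\qquad
\mu_\vp:=\frac{\om_e^n}{n!},\qquad T:=\frac{\om_e^{n-1}}{(n-1)!}\,.
\]
The points equidistribute according to $\mu_\vp$, which is carried by the droplet $D$.

Berman computed the limit of $p^{1-n}\,\IV[\NN_p[f]]$ when $f$ is supported in the bulk of $D$ \cite[Th.\,1.5]{Ber18}. For general $f$ he obtained asymptotic normality after division by the standard deviation when $n\geq2$, but located the variance only between the orders $p^{n-1}$ and $o(p^n)$. He raised the behavior at the boundary as an open problem, the difficulty being that so little is known about $\partial D$. Ioos \cite{Ioo25} recently computed the boundary contribution for partial Bergman kernels defined by a circle action. Local edge limits for special classes of potentials on $\C^n$ were obtained by Molag \cite{Mol26}.

There is no limit for all weights. Indeed, take the product of a one-dimensional process with a spectral gap and any other process. For $f$ depending on the first factor, the variance is the oscillating one-dimensional variance times the dimension of the second space. We show that this is exceptional as soon as $n\geq 2$.

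Following Hunt, Sauer and Yorke \cite{HSY92}, a Borel set of smooth weights is \emph{shy} if there is a compactly supported probability measure on $C^\infty(X,\R)$ for which all its translates are null. A property holds for \emph{almost every} smooth weight if it fails only inside a shy set. Countable unions of shy sets are shy, and the complement of a shy set is dense. For $f\in C^1(X,\R)$, set
\begin{equation}\label{Qdef}
Q_\vp(f):=\inf\Big\{\int_X du\wedge d^cu\wedge T~\Big|~u-f\in C_c^\infty(X\setminus D,\R)\Big\}\,.
\end{equation}
Our main result is the following.

\begin{theorem}\label{mainth}
Assume $n\geq2$. For almost every smooth weight $\vp$ on $L$, the following holds for every continuous positive volume form and every $f\in C^1(X,\R)$:
\begin{gather}
\lim_{p\to\infty}p^{1-n}\,\IV\big[\NN_p[f]\big]=Q_\vp(f)\,,\label{Varmain}\\
\lim_{p\to\infty}p^{1-n}\log\IE\big[e^{\NN_p[f]-\IE[\NN_p[f]]}\big]=\tfrac12\,Q_\vp(f)\,,\label{Szego}
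\end{gather}
and $p^{\frac{1-n}2}(\NN_p[f]-\IE[\NN_p[f]])$ converges in distribution to a centered normal variable of variance $Q_\vp(f)$. If $f$ is smooth, then $Q_\vp(f)=-\frac d{dt}\big|_{t=0}\int_X f\,d\mu_{\vp+tf}$.
\end{theorem}

The last formula identifies the variance, up to sign, with the Hessian of the energy at equilibrium of Berman and Boucksom \cite{BB10}, as suggested by the large deviation heuristics of \cite[\S\,7]{Ber18}. The integral \eqref{Qdef} splits into the $H^1$-term on $D$ and a minimal Dirichlet energy on $X\setminus D$. On a disc, the latter is an $H^{1/2}$-norm squared, which explains the formulas of \cite{RV07,Ioo25}. Here, however, $D$ may have any number of components and $X\setminus D$ any topology.

Theorem \ref{mainth} extends to weights with poles.

\begin{cor}\label{maincor}
Assume $n\geq 2$, and consider one of the following spaces:
\begin{enumerate}
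\item the sections of $L'^p$ vanishing to order $p$ along an effective divisor $Z$, where $L'$ carries a smooth weight $\vp'$ and $L'\otimes\mathcal O(-Z)$ is ample;
\item the polynomials of degree at most $p$ in $L^2(\C^n,e^{-p\vp'})$, where $\vp'$ is smooth and $\vp'\geq(1+\ve)\log|z|^2$ near infinity for some $\ve>0$.
\end{enumerate}
Then the limit theorems of Theorem \ref{mainth} hold for the weight $\vp'+g$, for almost every $g\in C^\infty(X,\R)$, with $X=\mathbb P^n$ in the second case.
\end{cor}

We do not describe the exceptional weights. In particular, circle-invariant weights form a shy set, so that Theorem \ref{mainth} does not contain the result of \cite{Ioo25}.

The proof uses no asymptotic expansion near $\partial D$. The derivative of $\vp\mapsto\vp_e(z)$ is a probability measure $\pi_z$ on $D$, which plays the role of harmonic measure. Theorem \ref{thin} shows that, for $n\geq2$, these measures are carried by sets with very small overlap. Theorem \ref{layer} deduces that the difference between the Bergman kernel and the partial Bergman kernel of a divisor converges, on average over the divisor, to an average of the $\pi_z$. In dimension one, this corresponds to the convergence of the density of the top orthogonal polynomial to harmonic measure. That convergence holds for regular connected droplets \cite{AHM10,HW21}, and fails in general in the presence of several components, as in the work of Widom \cite{Wid69}. In higher dimension there are about $p^{n-1}$ top polynomials, and small overlap forces their errors to average out. Finally, we recover the covariance in Section \ref{DPPsec} by moving the divisor.

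\section{Bergman kernels and equilibrium weights}

We fix notation and recall the results we use in Section \ref{setting}. Section \ref{ineqsec} contains inequalities valid for arbitrary weights, and Section \ref{harmsec} introduces the measures $\pi_z$.

\subsection{Setting}\label{setting}

From now on $n\geq2$. Fix $\ell$ such that $A:=L^\ell$ is very ample, and a Hermitian product on $V:=H^0(X,A)$. We write $|s|_w$ for the pointwise norm of a section $s$ for a weight $w$. A weight $\psi$ is \emph{Fubini--Study} if $\sum_a|\sigma_a|^2_\psi\equiv1$ for finitely many holomorphic sections $\sigma_a$. In that case we set $\kappa_\psi(x,y):=|\sum_a\sigma_a(x)\otimes\overline{\sigma_a(y)}|_\psi\leq1$.

Let $\vp_A$ be the Fubini--Study weight of an orthonormal basis of $V$. Set $\om:=dd^c\vp_A$ and $dv:=\om^n$. The distance $d:=(1-\kappa_{\vp_A}^2)^{1/2}$ is comparable to the Riemannian one. For $\sigma\in V\setminus\{0\}$, we write $|\sigma|:=|\sigma|_{\vp_A}$, we let $Y_\sigma$ be its divisor, and we set $\lambda_\sigma:=\vp_A+\log|\sigma|^2$. Let $d\sigma$ be the Lebesgue measure on $V$ and $\IE_\sigma$ the standard Gaussian average. Recall that $\IE_\sigma[Y_\sigma]=\om$ as currents.

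For a weight $w$ on a line bundle $E$, let $P_w(x,y)$ be the Bergman kernel of $H^0(X,E)\subset L^2(e^{-w}dv)$. Its pointwise norm is always taken with respect to $w$, and its \emph{Bergman function} is
\begin{equation}\label{extremal}
B[w](y):=|P_w(y,y)|=\max_{s\neq0}\,|s(y)|_w^2/\|s\|_w^2\,.
\end{equation}
We identify $B[w]$ with the measure $B[w]\,dv$, and write $\nu(b):=\int b\,d\nu$ for a measure $\nu$. Note that $B[w-\lambda_\sigma]$ is the Bergman function of the subspace of sections divisible by $\sigma$. A change of volume form amounts to replacing $p\vp$ by $p\vp+\gamma$ for a function $\gamma$.

The \emph{bulk} is the open set $D^+:=\mathring D\cap\{dd^c\vp>0\}$. We use the following known results.

\begin{itemize}
\item[(F1)] The $C^{1,1}$-norm of $\vp_e$ is bounded in terms of the $C^2$-norm of $\vp$ \cite{Ber09,CZ19}. The measure $\mu_\vp$ is carried by $D$, and $\vp\mapsto\mu_\vp$ is the differential of a function of $\vp$, the energy at equilibrium \cite{BB10}.
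\item[(F2)] In $D^+$, Bergman functions have the usual Tian--Catlin--Zelditch expansion \cite[Th.\,1.7]{Ber09}. By the formula for its second coefficient \cite[Ch.\,4]{MM07}, for smooth weights $\gamma,\gamma'$ on powers of $A$, we have weakly on $D^+$
\[
p^{1-n}\big(B[p\vp+\gamma]-B[p\vp+\gamma']\big)\longrightarrow dd^c(\gamma-\gamma')\wedge T\,.
\]
\item[(F3)] If $Y=Y_\sigma$ is smooth, then $p^{1-n}$ times the Bergman measure of $(Y,L^p,p\vp_e,\om^{n-1})$ has bounded density and converges in $L^1$ to $T|_Y$ \cite[Th.\,1.2, Rmk.\,1.8]{Ber09}.
\item[(F4)] For $p$ large, every $s\in H^0(Y,L^p)$ extends to $X$ with $\int_X|s|^2_{p\vp_e}dv\leq C\int_Y|s|^2_{p\vp_e}\om^{n-1}$. The constant is uniform for $\vp$ bounded and $\sigma$ in a compact set of sections with smooth divisor. This is the Ohsawa--Takegoshi--Manivel theorem \cite{Dem00} for the weight $(p-j\ell)\vp_e+j\vp_A$, with $j$ large and fixed.
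\item[(F5)] If the second derivatives of $w$ are $O(k)$ and $s$ is holomorphic, then $|s(x)|^2_w$ is at most $C$ times its mean over $B(x,k^{-1/2})$. This is the submean value inequality.
\end{itemize}

\subsection{Inequalities for Bergman functions}\label{ineqsec}

The two lemmas below hold in any dimension, for any weight $w$ on $E$ which differs from a smooth one by a bounded function.

\begin{lem}\label{ineq}
Let $h\geq0$ be continuous and positive almost everywhere, and let $\psi$ be the Fubini--Study weight of nonzero sections $\sigma_a$. Set $\lambda_a:=\psi+\log|\sigma_a|_\psi^2$. Then, assuming $h(y)>0$ in the first line,
\begin{gather}
B[w-\log h](y)\geq B[w](y)-\int_X\Big(\frac{h(x)}{h(y)}-1\Big)|P_w(x,y)|^2\,dv(x)\,,\label{tangent}\\
B[w]-B[w-\psi]\geq\sum_a|\sigma_a|^2_\psi\,\big(B[w]-B[w-\lambda_a]\big)\geq0\,,\label{mixture}\\
\int_X\big(1-\kappa_\psi(x,y)^2\big)|P_w(x,y)|^2\,dv(x)\leq B[w+\psi](y)-B[w](y)\,.\label{kappa}
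\end{gather}
\end{lem}
\begin{proof}
Set $B:=B[w](y)$ and $I:=h(y)^{-1}\int h\,|P_w(\cdot,y)|^2dv$. Testing \eqref{extremal} with $P_w(\cdot,y)$ gives $B[w-\log h](y)\geq B^2/I\geq2B-I$, which is \eqref{tangent}.

Next set $t_a:=|\sigma_a(y)|_\psi^2$, so that $\sum t_a=1$, and $B_a:=B[w-\lambda_a](y)\leq B$. If $|s(y)|_{w-\psi}=1$, then
\[
\|s\|^2_{w-\psi}=\sum_a\|\sigma_as\|^2_w\geq\sum_{t_a>0}t_a/B_a\geq\Big(\sum_at_aB_a\Big)^{-1}.
\]
This gives \eqref{mixture}. Finally, $h:=\kappa_\psi(\cdot,y)^2$ is the squared $\psi$-norm of a holomorphic section. Hence $B[w+\psi]\geq B[w-\log h]$, and \eqref{kappa} follows from \eqref{tangent}.
\end{proof}

Write $\Cov_w(f,b)$ for the covariance of $\NN[f]$ and $\NN[b]$ for the process of $(E,w)$, and $\IV_w(f):=\Cov_w(f,f)$. Recall the standard formulas
\begin{equation}\label{cov}
\Cov_w(f,b)=-\frac d{dt}\Big|_{t=0}B[w+tf](b)=-\iint b(y)\big(f(x)-f(y)\big)|P_w(x,y)|^2\,dv\,dv\,.
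\end{equation}

\begin{lem}\label{varbound}
We have
\[
\iint d(x,y)^2|P_w(x,y)|^2\,dv\,dv\leq h^0(E\otimes A)-h^0(E)\,.
\]
In particular $\IV_w(f)\leq C\Lip(f)^2p^{n-1}$ if $E=L^p$. Moreover, for any bounded function $\gamma$,
\begin{equation}\label{compare}
e^{-\osc\gamma}\,\IV_w(f)\leq\IV_{w+\gamma}(f)\leq e^{\osc\gamma}\,\IV_w(f)\,.
\end{equation}
\end{lem}
\begin{proof}
Integrate \eqref{kappa} with $\psi=\vp_A$, and symmetrize \eqref{cov}. For \eqref{compare}, note that $\IV_w(f)$ is the squared Hilbert--Schmidt norm of multiplication by $f$ from $H^0(X,E)$ to $L^2/H^0(X,E)$. Adding $\gamma$ to $w$ multiplies the squared norms on both spaces by factors between $e^{-\sup\gamma}$ and $e^{-\inf\gamma}$.
\end{proof}

\subsection{Harmonic measures}\label{harmsec}

The map $\vp\mapsto\vp_e$ is increasing, concave and $1$-Lipschitz for the uniform norm. We first show that the droplet grows at a definite speed, by a translation argument in the spirit of Bedford and Taylor \cite{BT76}.

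\begin{lem}\label{growth}
Assume that $\vp+g$ is smooth with positive curvature. There is $c>0$, locally uniform in $\vp$, such that for small $t>0$ the $ct$-neighborhood of $D(\vp)$ lies in $D^+(\vp+tg)$.
\end{lem}
\begin{proof}
The weight $\psi:=(1-t)\vp_e+t(\vp+g)$ satisfies $dd^c\psi\geq c_0t\om$. The function $v:=\vp+tg-\psi\geq0$ is uniformly Lipschitz and vanishes on $D(\vp)$. Let $x\in D(\vp)$. Then $dd^c(\vp+tg)\geq c_0t\om$ at $x$, so that this form is positive on $B(x,ct)$.

In a coordinate ball of fixed radius centered at $x$, and for $0<|h|\leq ct$, set
\[
v'(y):=v(y-h)+C_1|h|\,|y-x-h|^2\,.
\]
For $C_1$ large, $v'>v$ near the boundary of the ball. Moreover $dd^c(\vp+tg-v')\geq(c_0t-C|h|)\om\geq0$ if $c$ is small. Thus $\max(\psi,\vp+tg-v')$, extended by $\psi$, is a psh weight below $\vp+tg$ which touches it at $x+h$.
\end{proof}

Fix a countable dense subset $\mathcal G\subset C^\infty(X,\R)$.

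\begin{defi}\label{regdef}
A smooth weight $\vp$ is \emph{regular} if for all $g\in\mathcal G$ we have
\begin{equation}\label{second}
\int_X\big(2\vp_e-(\vp+tg)_e-(\vp-tg)_e\big)\,dv=O(t^2)\quad\text{as }t\to0\,,
\end{equation}
and if $t\mapsto\Vol D(\vp+tg)$ is differentiable at $0$ whenever $\vp+g$ has positive curvature.
\end{defi}

\begin{prop}\label{regprop}
Almost every smooth weight is regular. If $\vp$ is regular, then
\begin{equation}\label{mink}
\Vol(D\setminus D^+)=0\quad\text{and}\quad\Vol\{0<d(\cdot,D)<r\}\leq Cr\,,
\end{equation}
and for almost every $z\in X$ there is a probability measure $\pi_z$ on $D$ such that, for all $f\in C^0(X,\R)$,
\begin{equation}\label{pidef}
u_f(z):=\pi_z(f)=\frac d{dt}\Big|_{t=0}(\vp+tf)_e(z)\geq(\vp+f)_e(z)-\vp_e(z)\,.
\end{equation}
We have $\pi_z=\delta_z$ if $z\in D$, and $\pi_z(D^+)=0$ if $z\notin D^+$. Every psh weight $\psi$ on $L$ satisfies
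\begin{equation}\label{jensen}
(\psi-\vp_e)(z)\leq\pi_z(\psi-\vp_e)\,.
\end{equation}
If $\psi$ is smooth with positive curvature, then
\begin{equation}\label{Jdef}
J_\psi(z):=\pi_z(\psi-\vp_e)-(\psi-\vp_e)(z)\geq c\,d(z,D)^2\,.
\end{equation}
\end{prop}
\begin{proof}
The first condition of Definition \ref{regdef} concerns a concave function of $t$. By Lemma \ref{growth}, the second concerns a monotone one. Hence each fails only on a null subset of every line directed by $g$, which proves the first claim. Lemma \ref{growth} also gives $D(\vp-tg)\subset D^+(\vp)$ and $\{d(\cdot,D)<ct\}\subset D(\vp+tg)$, whence \eqref{mink}.

By \eqref{second}, for almost every $z$ the concave Lipschitz functional $f\mapsto(\vp+f)_e(z)$ is differentiable at $0$ in a dense set of directions, hence in all directions. Its derivative is linear and positive, and equals $1$ on the constant $1$. This defines $\pi_z$. Taking $f=\vp_e-\vp$ in \eqref{pidef} shows that $\pi_z$ is carried by $D$. Letting $f$ decrease to $\psi-\vp$ gives \eqref{jensen}. For $z\in D$, the measure $\delta_z$ is a supergradient, so it equals $\pi_z$. The remaining two claims follow from \eqref{jensen}, applied to $\vp_e-\ve\chi$ with $0\leq\chi\in C_c^\infty(D^+)$, and to $\psi-c\,d(\cdot,z)^2$.
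\end{proof}

The measures $\pi_z$ are Jensen measures in the usual sense of pluripotential theory. They determine the form \eqref{Qdef} as follows; see \cite{Li26} for related variational formulas.

\begin{prop}\label{hessian}
Let $\vp$ be regular. The form $Q(f,b):=-\int_Xu_b\,dd^cf\wedge T$ is symmetric on $C^{1,1}(X,\R)$. For smooth $f$ and $b$, we have $Q(f,b)=-\frac d{dt}\big|_{t=0}\mu_{\vp+tb}(f)$ and $Q(f,f)=Q_\vp(f)$.
\end{prop}
\begin{proof}
For $b$ smooth, set $w_t^b:=((\vp+tb)_e-\vp_e)/t$ and $T_t:=\frac1{n!}\sum_{j=0}^{n-1}(dd^c(\vp+tb)_e)^j\wedge\om_e^{n-1-j}$. Then
\[
t^{-1}(\mu_{\vp+tb}-\mu_\vp)(f)=\int_Xw_t^b\,dd^cf\wedge T_t\,.
\]
Here $w^b_t\to u_b$ boundedly almost everywhere, and $T_t\to T$ weakly with bounded coefficients. This gives the derivative. On a plane through $\vp$, the energy at equilibrium thus has a Lipschitz gradient with linear directional derivatives at $\vp$. It is therefore twice differentiable at $\vp$, and $Q$ is symmetric on smooth functions. Symmetry extends to $C^{1,1}$ by mollification.

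Let $\mathsf H$ be the Hilbert space obtained from $C^{1,1}$ and the form $\langle u,v\rangle:=\int du\wedge d^cv\wedge T$. For $t>0$ we have $w_t^b\leq b$ on $D$ and $w_t^b\geq b$ on $D(\vp+tb)$. Since $T\leq nT_t$, this gives
\[
\langle w_t^b,w_t^b\rangle\leq nt^{-1}(\mu_\vp-\mu_{\vp+tb})(w_t^b)\leq nt^{-1}(\mu_\vp-\mu_{\vp+tb})(b)\leq C\,.
\]
So $w_t^b$ converges weakly in $\mathsf H$ to an element $\tilde b$ with $\langle u,\tilde b\rangle=Q(u,b)=Q(b,u)$ for all $u\in C^{1,1}$. This quantity depends only on $u|_D$.

After scaling $f$, choose $g$ such that $\vp+g$ and $\vp+g+f$ have positive curvature. By Lemma \ref{growth}, $w_t^{g+f}-w_t^g$ equals $f$ on $D$, and it converges weakly to $\tilde f$. Hence $\tilde f$ lies in the closure of $f+\{v\in C^{1,1}:v|_D=0\}$, and is orthogonal to all such $v$. It is thus the element of minimal norm of this closure, and $\langle\tilde f,\tilde f\rangle=Q(f,f)$. By truncation and mollification, these $v$ lie in the closure of $C_c^\infty(X\setminus D)$.
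\end{proof}

\section{Partial Bergman kernels of divisors}

In Section \ref{thinsec} we show that the harmonic measures have small overlap. In Section \ref{layersec} we deduce the asymptotics of partial Bergman kernels.

For each $m\geq1$ set $\delta:=2^{-m}$, and fix a smooth partition of unity $\chi_i=\chi_{m,i}$, $1\leq i\leq M$, with $M\asymp\delta^{-2n}$ and $\|\chi_i\|_{C^r}\leq C_r\delta^{-r}$. We require that $\chi_i$ be supported in a ball of radius $\delta$, and that the concentric balls $B_i$ of radius $3\delta$ have bounded overlap.

\subsection{Overlap of the harmonic measures}\label{thinsec}

For a regular weight, set
\begin{equation}\label{Idef}
I_m(z):=\Big\{i~\Big|~\pi_z(\chi_i)>\delta^{-1/4}\int_X\pi_{z'}(\chi_i)\,dv(z')\Big\},\qquad
\Theta_m(z):=\sum_{i\notin I_m(z)}\pi_z(\chi_i)\,.
\end{equation}
By Markov's inequality, we have for every $i$
\begin{equation}\label{overlap}
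\Vol\{z~|~i\in I_m(z)\}\leq\delta^{1/4}\,.
\end{equation}
The main result of this section says that the indices in $I_m(z)$ carry almost all of $\pi_z$.

\begin{theorem}\label{thin}
If $\vp$ is regular, then $\int_X\Theta_m\,\om\wedge T\to0$ as $m\to\infty$.
\end{theorem}

Fix $r_0>0$ and $0<\tau<\frac14$, and set $\Omega:=\{d(\cdot,D)>r_0\}$. Constants may depend on $\vp$, $r_0$ and $\tau$. Set $k:=4\delta^{-2}$, and consider on $L^k$ the weight $\psi:=(k-j\ell)\vp_e+j\vp_A$, where $j$ is fixed with $j\om+\mathrm{Ric}(dv)\geq\om$. Set $\rho:=\one_\Omega+k^{-3}$. Let $K$ and $K^\rho$ be the reproducing kernels of $H^0(X,L^k)$ for the measures $e^{-\psi}dv$ and $\rho\,e^{-\psi}dv$. Their pointwise norms and diagonal values are all measured with $\psi$.

\begin{lem}\label{outside}
We have $\int_\Omega K^\rho(z,z)\,dv\leq Ck^{n-1}\log k$. Moreover, the set $\{z:K(z,z)<k^{n-1-\tau}\}$ has $\om\wedge T$-measure tending to $0$.
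\end{lem}
\begin{proof}
Set $w:=\psi-\log\rho$ and $q:=\lceil C_1\log k\rceil$. By \eqref{mixture}, $B[w]-B[w-q\vp_A]$ is nonnegative, and its integral is $O(qk^{n-1})$.

If $s\in H^0(X,L^{k-q\ell})$ has unit norm for $w-q\vp_A$, then (F5) gives $|s|^2_{k\vp_e-q\vp_A}\leq Ck^{n+3}$ on $X$. Apply \eqref{jensen} to the psh weight on $L$ defined by $s$. We get
\[
|s(z)|^2_{k\vp_e-q\vp_A}\leq Ck^{n+3}\exp\big(-q\ell\,J_{\vp_A/\ell}(z)\big)\,.
\]
By \eqref{Jdef}, $B[w-q\vp_A]\leq1$ almost everywhere on $\Omega$ if $C_1$ is large. This proves the first claim.

By (F3) and (F4), the set in the second claim has $T|_{Y_\sigma}$-measure tending to $0$ for each smooth $Y_\sigma$. It remains to apply $\IE_\sigma$.
\end{proof}

Choose $g\in\mathcal G$ such that $\vp_+:=\vp+g$ has positive curvature $\om_+$. Let $\bar\pi$ be the measure on $D$ given by $\bar\pi(b):=\int u_b\,\om_+\wedge T$. Define
\[
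H(y):=k^{1-n}\int_X|K(y,x)|^2\rho(x)\,dv(x)\,,
\]
and let $H_i$ be the mean of $H$ over $B_i$. We call $i$ \emph{light} if $H_i\leq k^\tau$, and \emph{heavy} otherwise.

\begin{lem}\label{hardy}
We have $\sum_{i\text{ heavy}}\bar\pi(\chi_i)\to0$.
\end{lem}
\begin{proof}
We use the following substitute for a Green function of $X\setminus D$:
\[
G:=\delta^{-1}\big((\vp-\delta g)_e-\vp_e\big)+\vp_+-\vp_e\,.
\]
It is uniformly bounded, $\delta G$ is bounded in $C^{1,1}$, and $dd^cG\geq-2\delta^{-1}\om_e$. Write $J:=J_{\vp_+}$. Since $\vp_+-\vp_e=g$ on $D$, we have
\[
G+J=\delta^{-1}\big((\vp-\delta g)_e-\vp_e+\delta u_g\big)\,.
\]
By \eqref{pidef} and \eqref{second}, this function is nonpositive and $O(\delta)$ in $L^1$. In particular $G\leq-J\leq0$, and $|G|\geq c$ on $\Omega$. By \eqref{jensen} we have $\pi_z(G)\geq(G+J)(z)$, so that
\begin{equation}\label{Gsmall}
\bar\pi(|G|)\leq C\delta\,.
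\end{equation}
Next apply the symmetry of $Q$ to $\vp_+-\vp_e$ and $\chi_i$. Since $\om_e\wedge T$ is carried by $D$, where $u_{\chi_i}=\chi_i$, we get
\begin{equation}\label{cellmass}
\bar\pi(\chi_i)=\int_X\chi_i\,\om_+\wedge T+\int_XJ\,dd^c\chi_i\wedge T\leq C\delta^{2n}+C\delta^{2n-2}\sup_{B_i}|G|\,.
\end{equation}

We now prove a weighted estimate, following the method of Donnelly--Fefferman \cite{DF83} and Berndtsson--Charpentier \cite{BC00}. Set $a:=1-\tau$ and $\zeta:=-a\log(\delta-G)$. Then $dd^c\zeta\geq-2\delta^{-2}\om_e+a^{-1}d\zeta\wedge d^c\zeta$, so that for large $m$
\[
dd^c(\psi+\zeta)+\mathrm{Ric}(dv)\geq\om+a^{-1}d\zeta\wedge d^c\zeta\,.
\]
Fix $x$, write $K_x:=K(\cdot,x)$ and $\|K_x\|_*^2:=\int|K_x|^2e^\zeta dv$. Let $s$ be the orthogonal projection of $e^\zeta K_x$ on $H^0(X,L^k)$ for the weight $\psi+\zeta$. Then $s$ represents evaluation at $x$ for that weight. As $e^{-\zeta}\geq c\rho$, its squared norm is at most $CK^\rho(x,x)$.

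The difference $e^\zeta K_x-s$ is the minimal solution of $\bar\partial u=e^\zeta K_x\,\bar\partial\zeta$. The H\"ormander--Demailly estimate \cite{Dem82} bounds its squared norm by that of the right-hand side, with forms measured by the above lower bound for the curvature. This gives the bound $a\|K_x\|_*^2$. By Pythagoras' theorem,
\[
(1-a)\|K_x\|_*^2\leq CK^\rho(x,x)\,.
\]
We use this for $x\in\Omega$, and the trivial bound $\|K_x\|_*^2\leq C\delta^{-1}k^n$ elsewhere. Lemma \ref{outside} then gives
\begin{equation}\label{Hweight}
\int_XH\,(\delta+|G|)^{-a}\,dv\leq C\log k\,.
\end{equation}

Let $S$ be the set of $i$ such that $|G|\leq\delta\log k$ somewhere on $\Supp\chi_i$. By \eqref{Gsmall}, the other indices carry $\bar\pi$-mass $O(1/\log k)$. Since $\delta|G|$ is nonnegative and bounded in $C^{1,1}$, we have $|G|\leq C\delta\log k$ on $B_i$ for $i\in S$. Then \eqref{cellmass} and \eqref{Hweight} give
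\[
\sum_{i\in S}H_i\,\bar\pi(\chi_i)\leq C\delta^{a-1}(\log k)^3\leq Ck^{\tau/2}(\log k)^3\,.
\]
We conclude by Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Let $\Omega'$ be the set of $z\in\Omega$ with $K(z,z)\geq k^{n-1-\tau}$ and $K^\rho(z,z)\leq k^{n-1+\tau}$. By Lemma \ref{outside}, $(\om\wedge T)(\Omega\setminus\Omega')\to0$. For $z\in\Omega'$, set $\Phi_z:=k^{2-2n}|K(\cdot,z)|^2$, and let $I'(z)$ be the set of light $i$ with $\sup_{\Supp\chi_i}\Phi_z\geq k^{-1/2}$.

We have $\Phi_z\leq Ck^2$ everywhere. The extremal property of $K^\rho$ gives $\Phi_z\leq k^\tau H$, so that by (F5), $\Phi_z\leq Ck^{2\tau}$ on $\Supp\chi_i$ for light $i$. On the other hand, \eqref{jensen} gives
\[
\pi_z(\log\Phi_z)\geq\log\Phi_z(z)-C\geq-2\tau\log k-C\,.
\]
Comparing these bounds, we obtain
\begin{equation}\label{mostmass}
\sum_{i\notin I'(z)}\pi_z(\chi_i)\leq8\tau+5\sum_{i\text{ heavy}}\pi_z(\chi_i)+\frac C{\log k}\,.
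\end{equation}
Moreover $\int_{\Omega'}\Phi_z(y)\,dv(z)\leq k^{1-n}H(y)$. By (F5) and Markov's inequality, for every $i$,
\[
\Vol\{z\in\Omega'~|~i\in I'(z)\}\leq Ck^{\frac32+\tau-n}\leq C\delta^{1/2}\,,
\]
where we used $n\geq2$. For $z\in D$ set $I'(z):=\{i:\chi_i(z)>0\}$, which carries all of $\pi_z$ and satisfies the same volume bound. For all other $z$ set $I'(z):=\emptyset$.

By \eqref{Idef}, the integral over $z$ of $\sum_{i\in I'(z)\setminus I_m(z)}\pi_z(\chi_i)$ is $O(\delta^{1/4})$. With \eqref{mostmass} and Lemma \ref{hardy}, this gives
\[
\limsup_{m\to\infty}\int_X\Theta_m\,\om\wedge T\leq C\tau+C\Vol\{0<d(\cdot,D)\leq r_0\}\,,
\]
with $C$ independent of $\tau$ and $r_0$. Let both tend to $0$.
\end{proof}

\subsection{Asymptotics of the partial Bergman kernel}\label{layersec}

For a smooth weight $\gamma$ on a power of $A$, and for $\vp$ regular, define positive measures of bounded mass by
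\[
\nu^\gamma_{p,\sigma}:=p^{1-n}\big(B[p\vp+\gamma]-B[p\vp+\gamma-\lambda_\sigma]\big)\,,\qquad
\nu_\sigma(b):=\int_{Y_\sigma}u_b\,T\,.
\]
The second is defined for almost every $\sigma$. The main result of this section is the following.

\begin{theorem}\label{layer}
Almost every smooth weight $\vp$ is regular and satisfies, for all $\gamma$ and all $\alpha\in C_c^0(V\times X)$,
\begin{equation}\label{layerfla}
\lim_{p\to\infty}\int_V\nu^\gamma_{p,\sigma}\big(\alpha(\sigma,\cdot)\big)\,d\sigma=\int_V\nu_\sigma\big(\alpha(\sigma,\cdot)\big)\,d\sigma\,.
\end{equation}
\end{theorem}
\begin{proof}
Shifting $p$, we may assume that $\gamma$ is a function. Fix $\gamma$, a continuous function $0\leq b\leq1$, and a continuous probability density $\beta$ on $V$ with compact support among the sections with smooth divisor. Set $N:=h^0(Y_\sigma,L^p)$, which does not depend on $\sigma$ for large $p$, and
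\[
\Xi_p(\vp):=\frac{p^{n-1}}N\int_V\nu^\gamma_{p,\sigma}(b)\,\beta(\sigma)\,d\sigma\,.
\]

Choose $\sigma$ with law $\beta\,d\sigma$. Then choose nodes $z_1,\dots,z_N$ according to the determinantal process of $(Y_\sigma,L^p,p\vp_e,\om^{n-1})$, and choose $j\in\{1,\dots,N\}$ uniformly. Let $\vartheta_p^\vp$ be the law of $z_j$. By (F5), $\vartheta_p^\vp\leq C\,dv$, uniformly for $\vp$ bounded in $C^2$. By (F3), $\vartheta^\vp_p$ converges in total variation to a constant multiple of $\int\beta(\sigma)[Y_\sigma]\wedge T\,d\sigma$, which is at most $C\om\wedge T$.

Set $c_p(\vp):=\vartheta_p^\vp(u_b)$. We will prove that
\begin{equation}\label{goal}
\liminf_{p\to\infty}\big(\Xi_p(\vp)-c_p(\vp)\big)\geq0
\end{equation}
for all regular $\vp$ outside a shy set. Applied to $b$ and $1-b$, this gives \eqref{layerfla} for $\alpha=\beta b$. Countably many triples $(\gamma,\beta,b)$ suffice, since masses are bounded and since $\Xi_p$ is uniformly Lipschitz in $\gamma$ by \eqref{lip} below.

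\medskip
\noindent\emph{Step 1: a random weight.}
Fix any smooth weight $\vp^0$, and let
\[
\vp:=\vp^0+\sum_{m,i}\xi_{m,i}\chi_{m,i}\,,
\]
where the $\xi_{m,i}$ are independent and uniform in $[-a_m,a_m]$, with $a_m:=2^{-m^2}$. The law of the sum has compact support in $C^\infty$. We must show that, almost surely, $\vp$ satisfies \eqref{goal} if it is regular.

Given $p$, take $m:=\lceil(\log p)^{1/3}\rceil$ and $\ve:=a_m^2$. Then $M$ and $1/\ve$ are $p^{o(1)}$, while $1/\delta$ exceeds every power of $\log p$. Set
\[
\Delta:=\sum_{i=1}^M\big(2\vp_e-(\vp+\ve M\chi_i)_e-(\vp-\ve M\chi_i)_e\big)\geq0\,.
\]
For a concave $1$-Lipschitz function on $\R$, the second difference of step $h$ has integral at most $2h^2$ in absolute value. So the expectation of $\int\Delta\,dv$ is at most $C\ve^2M^3/a_m$.

Fix $0<\eta<1$. We call $\vp$ \emph{good} at level $p$ if it is regular and
\[
\int_X\Delta\,dv\leq\ve/M\,,\qquad\vartheta_p^\vp(\Theta_m)\leq\eta\,.
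\]
We have $\sum_mM^4a_m<\infty$. By the Borel--Cantelli lemma and Theorem \ref{thin}, almost surely $\vp$ is good for all large $p$ if it is regular. It therefore suffices to prove that, for large $p$,
\begin{equation}\label{prob}
\mathbb P\big(\vp\text{ is good and }\Xi_p(\vp)<c_p(\vp)-6\eta\big)\leq p^{-2}\,.
\end{equation}

Condition on the coefficients of all levels other than $m$. Tile $[-a_m,a_m]^M$ by equal cubes with side between $M/2p$ and $M/p$. We prove \eqref{prob} conditionally on each cube containing a good weight. In such a cube choose a good $\vp^*$ for which $c^*:=c_p(\vp^*)$ is within $\eta$ of the supremum of $c_p$ over the good weights of the cube.

Use the coordinates $t\in\R^M$ given by $\vp_t:=\vp^*+\hat t/p$, with $\hat t:=\sum t_i\chi_i$. The cube becomes a cube $\mathcal C\ni0$ of side between $M/2$ and $M$. Let $\mathcal C'$ be its $1$-neighborhood for the supremum norm, so that $|\mathcal C'|\leq e^4|\mathcal C|$. Set $\Xi(t):=\Xi_p(\vp_t)$. From now on $\pi_z$, $I_m$, $\Delta$ and the random data $(\sigma,z_1,\dots,z_N,j)$ refer to $\vp^*$. They do not depend on $t$, and $\mathbf E$ denotes expectation over these data.

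\medskip
\noindent\emph{Step 2: decomposition along the nodes.}
Equip $H^0(X,L^p)$ with the weight $w_t:=p\vp_t+\gamma$. Let $\mathcal H_j$ be the subspace of sections vanishing at $z_1,\dots,z_j$. Almost surely $\mathcal H_N$ consists of the sections vanishing on $Y_\sigma$. Let $s_j$ be a unit vector in $\mathcal H_{j-1}\ominus\mathcal H_j$, and set
\[
\nu_j:=|s_j|^2_{w_t}\,dv\,,\qquad G_j(t):=\log|s_j(z_j)|^2_{p\vp^*_e}\,.
\]
Then $\Xi(t)=\mathbf E[\nu_j(b)]$. Up to normalization, $s_j$ is the element of minimal norm in $\mathcal H_{j-1}$ with a prescribed value at $z_j$. The derivative of this minimizer, when the weight varies by $h$, is the projection of $h$ times the minimizer on $\mathcal H_j$. Hence
\begin{equation}\label{lip}
\partial_hG_j=\nu_j(h)\,,\qquad|\partial_h\nu_j(b)|\leq6\|h\|_\infty\,.
\end{equation}

We claim that $R_j(t):=G_j(t)-\pi_{z_j}(\hat t)$ satisfies
\begin{equation}\label{Rbound}
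\mathbf E\,|R_j(t)|\leq C\log p\qquad\text{for all }t\in\mathcal C'\,.
\end{equation}
Set $M':=M+1$, and
\[
U:=p\big((\vp_t)_e-\vp_e^*\big)\,,\qquad
U^\flat:=\frac{M'}\ve\Big(\big(\vp^*+\ve\hat t/M'\big)_e-\vp^*_e\Big)\,.
\]
The function $\ve\hat t/M'$ is a convex combination of the $\pm\ve M\chi_i$. Concavity thus gives
\begin{equation}\label{sandwich}
U^\flat(z)\leq U(z)\leq\pi_z(\hat t)\leq U^\flat(z)+M'\Delta(z)/\ve\,.
\end{equation}
The last term has bounded $\mathbf E$-mean at $z_j$, because $\vp^*$ is good. By (F5) and the definition of the envelope, $|s_j|^2_{p(\vp_t)_e}\leq Cp^n$ on $X$. Thus $G_j\leq U(z_j)+C\log p$, and $R_j\leq C\log p$.

It remains to bound $\mathbf E[G_j-U(z_j)]$ from below. For $s\in[0,1]$, let $\varrho_s$ be the density of the determinantal process on $Y_\sigma$ with weight $p\vp^*_e+sU$, and let $E_s$ be its expectation. The matrix $(s_i(z_j))$ is triangular. By (F4), the Gram matrix of the $s_i|_{Y_\sigma}$ for the weight $p(\vp_t)_e$ is bounded below by a positive constant. Therefore
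\[
\sum_j\big(G_j-U(z_j)\big)\geq\log\varrho_1(z_1,\dots,z_N)-CN\,.
\]
Jensen's inequality gives $E_0\log\varrho_0\geq-CN$, while
\[
E_0\log\frac{\varrho_0}{\varrho_1}=E_0\,\NN[U]+\log E_0\,e^{-\NN[U]}=\int_0^1(E_0-E_s)\,\NN[U]\,ds\,.
\]
By \eqref{sandwich}, the contribution of $U-U^\flat\geq0$ to this integral is at most $CN$ after averaging over $\sigma$.

The difference $(E_0-E_s)\NN[U^\flat]$ is an integral of covariances of $\NN[U^\flat]$ and $\NN[U]$. We have $\Lip(U^\flat)\leq CM/\ve$, so Lemma \ref{varbound} on $Y_\sigma$ bounds the variance of $\NN[U^\flat]$ by $CM^2\ve^{-2}p^{n-2}$. The variance of $\NN[U]$ is at most $N\|U\|_\infty^2\leq CNM^2$. These covariances are thus $O(NM^2\ve^{-1}p^{-1/2})=o(N)$. Hence $\mathbf E[R_j]\geq-C$, and \eqref{Rbound} follows.

\medskip
\noindent\emph{Step 3: the error is a divergence.}
Set $b_i:=\inf_{\Supp\chi_i}b$ and $h_z:=\sum_{i\in I_m(z)}b_i\chi_i$, so that $0\leq h_z\leq b$. Since $\vp^*$ is good, $\mathbf E[\pi_{z_j}(h_{z_j})]\geq c^*-2\eta$ for large $p$. Choose a smooth function $\Gamma$ with $0\leq\Gamma'\leq1$, with $|\Gamma|\leq2(\log p)^2$, and with $\Gamma'=1$ on $[-(\log p)^2,(\log p)^2]$. Define a $C^1$ vector field $W$ on $\mathcal C'$ by
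\[
W_i(t):=b_i\,\mathbf E\big[\Gamma(R_j(t))\,\one_{\{i\in I_m(z_j)\}}\big]\,.
\]
By \eqref{overlap}, we have $\max_i|W_i|\leq\theta:=C\delta^{1/4}(\log p)^2$. By \eqref{lip} and \eqref{Rbound}, for large $p$,
\[
\dv W=\mathbf E\Big[\Gamma'(R_j)\big(\nu_j(h_{z_j})-\pi_{z_j}(h_{z_j})\big)\Big]\leq\Xi-c^*+3\eta\,.
\]

Let $\mathcal B:=\{t\in\mathcal C:\Xi(t)<c^*-5\eta\}$, and let $\mathcal B$ flow along $-W$ for the time $\eta/6\theta$. The trajectories stay in $\mathcal C'$, and $\Xi$ varies along them by at most $\eta$, by \eqref{lip}. Hence $\dv W\leq-\eta$ along them, so that the flow expands volumes by at least $e^{\eta^2/6\theta}$. We conclude that
\[
|\mathcal B|\leq e^4\,e^{-\eta^2/6\theta}\,|\mathcal C|\leq p^{-2}|\mathcal C|
\]
for large $p$. By the choice of $\vp^*$, the event in \eqref{prob} meets the cube inside $\mathcal B$. This concludes the proof.
\end{proof}

\section{Determinantal point processes}\label{DPPsec}

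In Section \ref{smoothsec}, we replace the divisors of Theorem \ref{layer} by smooth weights. We compute the covariance in Section \ref{covsec}, and prove Theorem \ref{mainth} and Corollary \ref{maincor} in Section \ref{CLTsec}.

Throughout, $\vp$ is a regular weight satisfying \eqref{layerfla}. In the first two sections $\gamma$ is a smooth function and $w:=p\vp+\gamma$. For a bounded function $\KK$ on $X\times X$, we set
\[
m_p(\KK):=p^{1-n}\iint\KK(x,y)\,|P_w(x,y)|^2\,dv(x)\,dv(y)\,.
\]
Suppose that $\KK$ vanishes on the diagonal, is of class $C^2$ in a neighborhood $\mathcal U$ of it, and vanishes for $y$ outside a closed set $S$. Then $\KK(x,y)+\KK(y,x)=O(d(x,y)^2)$. By Lemma \ref{varbound}, for small $\ve>0$,
\begin{equation}\label{kernelbound}
|m_p(\KK)|\leq C\|\KK\|_{C^2(\mathcal U)}\,m_p\big(d^2\,\one_{\{d\leq\ve,\;y\in S\}}\big)+C\ve^{-2}\|\KK\|_\infty\,,
\end{equation}
and $m_p(d^2)\leq C$.

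\subsection{Smoothing the divisors}\label{smoothsec}

For $\ve>0$, consider the Fubini--Study weight $\psi_\sigma=\psi_{\sigma,\ve}:=\vp_A+\log(|\sigma|^2+\ve^2)$. For a smooth weight $\gamma'$ on $A$, set
\[
\Lambda_p^{\gamma',\sigma}:=p^{1-n}\big(B[p\vp+\gamma']-B[p\vp+\gamma'-\psi_\sigma]\big)\,.
\]
By \eqref{mixture} these are positive measures, and their mass tends to $\int\om\wedge T$. By \eqref{cov} and Lemma \ref{varbound}, their values on a smooth function are equicontinuous in $(\gamma',\sigma,\ve)$, for the $C^1$-topology on $\gamma'$. It suffices to prove our convergence statements along a subsequence of any given subsequence. We may therefore assume that $\Lambda_p^{\gamma',\sigma}$ converges weakly to a measure $\Lambda^{\gamma',\sigma}$, for all $\gamma'$, $\sigma$ and $\ve$. Set $D^-:=X\setminus D^+$, and
\[
e(\ve):=\IE_\sigma\int_{D^-}\frac{\ve^2}{|\sigma|^2+\ve^2}\,d\nu_\sigma\,.
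\]

\begin{lem}\label{smoothing}
We have $e(\ve)=O(\ve\log\frac1\ve)$. On $D^+$ we have $\Lambda^{\gamma',\sigma}=dd^c\psi_\sigma\wedge T$ and $\nu_\sigma=[Y_\sigma]\wedge T$. On $D^-$ we have
\begin{equation}\label{TV}
\IE_\sigma\,\sup_{\gamma'}\,\big|\Lambda^{\gamma',\sigma}-\nu_\sigma\big|(D^-)\leq2e(\ve)\,.
\end{equation}
\end{lem}
\begin{proof}
The formulas on $D^+$ follow from (F2) and Proposition \ref{regprop}. By \eqref{mixture},
\[
\Lambda_p^{\gamma',\sigma}\geq\frac{|\sigma|^2}{|\sigma|^2+\ve^2}\,\nu^{\gamma'}_{p,\sigma}\,.
\]
Apply \eqref{layerfla} to a countable dense set of $\gamma'$. We get $\Lambda^{\gamma',\sigma}\geq\frac{|\sigma|^2}{|\sigma|^2+\ve^2}\nu_\sigma$ for almost every $\sigma$ and all $\gamma'$. Since the total mass is known, $\Lambda^{\gamma',\sigma}(D^-)=\int_{D^-}dd^c\psi_\sigma\wedge T$. By unitary invariance $\IE_\sigma\,dd^c\psi_\sigma=\om$, so that the Gaussian average of this mass is $(\om\wedge T)(D^-)=\IE_\sigma\,\nu_\sigma(D^-)$. This gives \eqref{TV}.

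To bound $e(\ve)$, we use $T|_{Y_\sigma}\leq C\om^{n-1}$, the Kac--Rice formula and \eqref{mink}:
\[
e(\ve)\leq C\int_{X\setminus D}\int_D\IE_\sigma\Big[\frac{\ve^2\,|\nabla\sigma(z)|^2}{|\sigma(y)|^2+\ve^2}~\Big|~\sigma(z)=0\Big]\,d\pi_z(y)\,dv(z)\,.
\]
Given $\sigma(z)=0$, the variable $\sigma(y)$ is Gaussian of variance $d(z,y)^2$. By the Cauchy--Schwarz inequality, the conditional expectation is at most $C\min(1,\ve/d(z,D))$. We conclude by \eqref{mink}.
\end{proof}

The next lemma shows that short-range correlations contribute only in the bulk.

\begin{lem}\label{tight}
There is $C>0$ such that for all closed $S\subset X$ and $0<\ve<1$,
\[
\limsup_{p\to\infty}\,m_p\big(d^2\,\one_{\{d\leq\ve,\;y\in S\}}\big)\leq C\big((\om\wedge T)(S\cap D^+)+e(\ve)\big)\,.
\]
\end{lem}
\begin{proof}
Represent $x$ and $y$ by unit vectors of $V^*$. Lagrange's identity gives
\[
1-\kappa_{\psi_\sigma}(x,y)^2\geq\frac{\ve^2\,|\sigma(x)-\langle x,y\rangle\sigma(y)|^2}{(|\sigma(x)|^2+\ve^2)(|\sigma(y)|^2+\ve^2)}\,.
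\]
The Gaussian variable $\sigma(x)-\langle x,y\rangle\sigma(y)$ has variance $d(x,y)^2$ and is independent of $\sigma(y)$. The event $|\sigma(y)|\leq\ve$ has probability at least $c\ve^2$. Hence, for $d(x,y)\leq\ve$,
\[
\IE_\sigma\big[\one_{\{|\sigma(y)|\leq\ve\}}\big(1-\kappa_{\psi_\sigma}(x,y)^2\big)\big]\geq c\,d(x,y)^2\,.
\]
By \eqref{kappa}, the upper limit in the statement is at most $C\,\IE_\sigma\,\Lambda^{\gamma+\psi_\sigma,\sigma}(S\cap\{|\sigma|\leq\ve\})$. By Lemma \ref{smoothing}, the part of this average coming from $D^+$ is at most $(\om\wedge T)(S\cap D^+)$, and the part coming from $D^-$ is at most $4e(\ve)$.
\end{proof}

\subsection{Asymptotics of the covariance}\label{covsec}

Set $\mathcal O:=\{(\sigma,y)\in V\times X:\sigma(y)\neq0\}$. For a bounded function $\alpha$ with compact support in $V\times X$, define
\[
\KK_\alpha(x,y):=\int_V\alpha(\sigma,y)\log\frac{|\sigma(x)|^2}{|\sigma(y)|^2}\,d\sigma\,,\qquad
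\nu(\alpha):=\int_V\nu_\sigma\big(\alpha(\sigma,\cdot)\big)\,d\sigma\,.
\]

\begin{prop}\label{moving}
If $\alpha\in C_c^\infty(\mathcal O,\R)$ satisfies $\int_V\alpha(\sigma,y)\,d\sigma=0$ for all $y$, then $m_p(\KK_\alpha)\to\nu(\alpha)$.
\end{prop}
\begin{proof}
The fibres of $\mathcal O\to X$ are connected. By the Poincar\'e lemma with compact supports, $\alpha$ is a linear combination of functions $\partial_\tau\alpha'$, with $\tau\in V$ and $0\leq\alpha'\in C_c^\infty(\mathcal O)$. So we may assume that $\alpha=\partial_\tau\alpha'$.

For small $t\neq0$, take $\ve:=t^2$ and set
\[
h_\sigma:=e^{\psi_{\sigma+t\tau}-\psi_\sigma}=1+\frac{2t\,\mathrm{Re}(\tau\bar\sigma)+t^2|\tau|^2}{|\sigma|^2+\ve^2}\,.
\]
With $\gamma':=\gamma+\psi_\sigma$, inequality \eqref{tangent} reads
\[
\Lambda_p^{\gamma',\sigma+t\tau}(y)-\Lambda_p^{\gamma',\sigma}(y)\leq p^{1-n}\int_X\Big(\frac{h_\sigma(x)}{h_\sigma(y)}-1\Big)|P_w(x,y)|^2\,dv(x)\,.
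\]
Integrate this against $\alpha'(\sigma,y)\,d\sigma\,dv(y)$ and let $p\to\infty$. On the support of $\alpha'$, the forms $dd^c\psi_\sigma$ and $dd^c\psi_{\sigma+t\tau}$ are $O(\ve^2)$. By Lemma \ref{smoothing}, the left-hand side tends to
\[
\int_V(\nu_{\sigma+t\tau}-\nu_\sigma)\big(\alpha'(\sigma,\cdot)\big)\,d\sigma+O\big(e(\ve)+\ve^2\big)=-t\,\nu(\alpha)+o(t)\,.
\]

The right-hand side is $m_p(\KK^t)$, with
\[
\KK^t(x,y):=\int_V\alpha'(\sigma,y)\Big(\frac{h_\sigma(x)}{h_\sigma(y)}-1\Big)d\sigma\,.
\]
Uniformly in $x$, the function $(h_\sigma(x)-1)/t$ converges to $\partial_\tau\log|\sigma(x)|^2$ in $L^1_{\mathrm{loc}}(d\sigma)$, since the term in $|\tau|^2$ contributes $O(|t|\log\frac1\ve)$. The convergence is smooth where $\sigma(x)\neq0$. After an integration by parts, we see that $\KK^t/t\to-\KK_\alpha$ uniformly on $X\times X$, and in $C^2$ near the diagonal. By \eqref{kernelbound}, $m_p(\KK^t)=-t\,m_p(\KK_\alpha)+o(t)$ uniformly in $p$. We have thus shown that
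\[
-t\,\nu(\alpha)\leq\liminf_{p\to\infty}\big(-t\,m_p(\KK_\alpha)\big)+o(t)\,.
\]
Using both signs of $t$ gives the result.
\end{proof}

\begin{theorem}\label{covth}
For all $f,b\in C^\infty(X,\R)$, we have $p^{1-n}\Cov_w(f,b)\to Q(f,b)$.
\end{theorem}
\begin{proof}
Assume first that $f=\int_V\beta(\sigma)\log|\sigma|^2d\sigma$, with $\beta\in C_c^\infty(V,\R)$ and $\int\beta\,d\sigma=0$. Then $f$ is smooth and $dd^cf=\int\beta(\sigma)[Y_\sigma]\,d\sigma$, so that $\nu(\beta b)=-Q(f,b)$. By \eqref{cov}, we must show that
\begin{equation}\label{target}
m_p(\KK_{\beta b})\longrightarrow\nu(\beta b)\,.
\end{equation}

Suppose first that $b$ has compact support in $D^+$. By (F2),
\[
p^{1-n}\big(B[w+tf]-B[w]\big)(b)\longrightarrow t\int_Xb\,dd^cf\wedge T\,.
\]
The $t$-derivatives of the left-hand side are equicontinuous, by Lemma \ref{varbound} and polarization. This gives \eqref{target} for such $b$.

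Given $\eta>0$, we may therefore assume, without increasing $\|b\|_\infty$, that $S:=\Supp b$ satisfies $(\om\wedge T)(S\cap D^+)\leq\eta$. It is enough to prove \eqref{target} up to an error $C\eta$, with $C$ depending only on $\beta$ and $\|b\|_\infty$. Fix a small $\ve$ with $e(\ve)\leq\eta$.

Let $\theta\in C_c^\infty(\R,[0,1])$ be equal to $1$ near $0$. Set
\[
\beta_r(\sigma,y):=\beta(\sigma)\,\theta\big(|\sigma(y)|^2/r^2\big)\,,\qquad c_r(y):=\int_V\beta_r(\sigma,y)\,d\sigma\,.
\]
Fix $\alpha_0\in C_c^\infty(\mathcal O)$ with $\int\alpha_0(\sigma,y)\,d\sigma\equiv1$. Proposition \ref{moving} applies to $\alpha_r:=b\,(\beta-\beta_r+c_r\alpha_0)$. As $r\to0$ we have $c_r=O(r^2)$, and therefore
\[
\limsup_{r\to0}|\nu(\alpha_r)-\nu(\beta b)|\leq C\,\IE_\sigma\,\nu_\sigma(S\cap Y_\sigma)\leq C\eta\,.
\]

It remains to estimate $\KK_{\beta b}-\KK_{\alpha_r}=b(y)(\KK_{\beta_r}-c_r\KK_{\alpha_0})$. By the Cauchy--Schwarz inequality, $\|\KK_{\beta_r}\|_\infty=O(r)$. Locally in $y$, choose unitary coordinates $\sigma=(\sigma_1,\sigma')$ depending smoothly on $y$, with $|\sigma(y)|=|\sigma_1|$. Near the diagonal we then have
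\[
|\sigma(x)|=\kappa_{\vp_A}(x,y)\,|\sigma_1+\sigma'\cdot\xi(x,y)|\,,
\]
with $\xi$ smooth and vanishing on the diagonal. The substitution $\sigma_1=ru$ shows that $c_r=O(r^2)$ in $C^2$, and that
\[
\KK_{\beta_r}=c_r\log\kappa_{\vp_A}^2+r^2\int\big(\Psi(\sigma'\cdot\xi/r)-\Psi(0)\big)\,d\sigma'\,,
\]
where
\[
\Psi(v):=\int_\C\beta(y;ru,\sigma')\,\theta(|u|^2)\log|u+v|^2\,du\,.
\]
The first and second derivatives of $\Psi$ in $v$ are bounded uniformly in $r$, together with their derivatives in $y$. Hence near the diagonal $\KK_{\beta_r}$ is $O(r)$ in $C^1$ and $O(1)$ in $C^2$.

It follows that, as $r\to0$, the difference $\KK_{\beta b}-\KK_{\alpha_r}$ tends to $0$ uniformly, with $C^2$-norm near the diagonal at most $C\|b\|_\infty+o(1)$. By \eqref{kernelbound} and Lemma \ref{tight},
\[
\limsup_{r\to0}\,\limsup_{p\to\infty}\,|m_p(\KK_{\beta b}-\KK_{\alpha_r})|\leq C\eta\,.
\]
This proves \eqref{target}.

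Both sides of the theorem are continuous in $f$ for the $C^1$-norm, uniformly in $p$, by Lemma \ref{varbound} and Proposition \ref{hessian}. Both vanish for constant $f$. It remains to see that the above functions, together with the constants, span a dense subspace of $C^1(X,\R)$. For $\tau\in V$ and $s\in\R$ we have
\[
\IE_\sigma\log|\sigma+s\tau|^2=\mathrm{const}+\sum_{k\geq1}\frac{(-1)^{k+1}}{k\cdot k!}\,s^{2k}|\tau|^{2k}\,.
\]
Differentiating $2k$ times at $s=0$ expresses $|\tau|^{2k}$ in the above form, with $\beta$ a Schwartz function of integral zero. Truncating $\beta$, we see that $|\tau|^{2k}$ lies in the $C^1$-closure of our span. By polarization, the functions $|\tau|^{2k}$ span all real polynomial functions on $\mathbb P(V^*)$, whose restrictions are dense in $C^1(X,\R)$.
\end{proof}

\subsection{Central limit theorem}\label{CLTsec}

\begin{proof}[Proof of Theorem \ref{mainth}]
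By Theorem \ref{layer}, almost every $\vp$ satisfies the assumptions of this section. Theorem \ref{covth} and Proposition \ref{hessian} then give \eqref{Varmain} for smooth $f$ and smooth volume forms, as well as the last formula of the theorem. Lemma \ref{varbound} extends \eqref{Varmain} to $f\in C^1$ and to continuous volume forms.

For $t\in\R$, Taylor's formula gives
\[
\log\IE\big[e^{t(\NN_p[f]-\IE[\NN_p[f]])}\big]=t^2\int_0^1(1-s)\,\IV_{p\vp+\gamma-stf}(f)\,ds\,.
\]
For $t=1$, formula \eqref{Szego} follows from \eqref{Varmain} by dominated convergence. For $t=\lambda p^{\frac{1-n}2}$ with $\lambda\in\R$ fixed, \eqref{compare} shows that the right-hand side tends to $\lambda^2Q_\vp(f)/2$. This proves the central limit theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
In both cases the space is $H^0(X,L^p)$ with $L$ ample. The weight $\vp$ on $L$ is smooth outside a divisor $Z$, and $\vp-\vp_A/\ell$ tends to $+\infty$ along $Z$. The volume form is bounded by $Ce^{C(\vp-\vp_A/\ell)}dv$.

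Fix $R>0$. The envelopes $(\vp+g)_e$ with $\|g\|_\infty<R$ are uniformly bounded above, since they are psh and uniformly bounded above on a ball. Truncating $\vp$, we find a neighborhood $U$ of $Z$ and a smooth weight $\tilde\vp\leq\vp$, equal to $\vp$ outside $U$, such that $\tilde\vp+g\geq(\vp+g)_e+1$ on $U$ for all such $g$. Then $\vp+g$ and $\tilde\vp+g$ have the same envelope and the same droplet.

Modify the volume form very close to $Z$ to make it continuous on $X$. For large $p$, the original process is obtained from that of $\tilde\vp+g$ by multiplying its density by $\prod_jh_p(x_j)$ and normalizing, where $0\leq h_p\leq1$ and $h_p=1$ outside $U$. By (F5) and the definition of the envelope, the process of $\tilde\vp+g$ has $O(p^ne^{-p})$ points in $U$ on average. The two laws are thus exponentially close in total variation, and this remains true after adding a bounded function to the weights $p(\vp+g)$ and $p(\tilde\vp+g)$. We conclude by applying Theorem \ref{mainth} to $\tilde\vp+g$, for each integer $R$.
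\end{proof}

\begin{thebibliography}{AHM15}

\bibitem[ACC22]{ACC22} Y.~Ameur, C.~Charlier and J.~Cronvall, \emph{The two-dimensional Coulomb gas: fluctuations through a spectral gap}, arXiv:2210.13959.

\bibitem[AC24]{AC24} Y.~Ameur and J.~Cronvall, \emph{On fluctuations of Coulomb systems and universality of the Heine distribution}, arXiv:2411.10288.

\bibitem[AHM10]{AHM10} Y.~Ameur, H.~Hedenmalm and N.~Makarov, \emph{Berezin transform in polynomial Bergman spaces}, Comm. Pure Appl. Math. \textbf{63} (2010).

\bibitem[AHM15]{AHM15} Y.~Ameur, H.~Hedenmalm and N.~Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. \textbf{43} (2015).

\bibitem[BT76]{BT76} E.~Bedford and B.~A.~Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976).

\bibitem[Ber09]{Ber09} R.~Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. \textbf{131} (2009). Numbering as in arXiv:0710.4375.

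\bibitem[Ber18]{Ber18} R.~Berman, \emph{Determinantal point processes and fermions on polarized complex manifolds: bulk universality}, in Algebraic and Analytic Microlocal Analysis, Springer, 2018. Numbering as in arXiv:0811.3341.

\bibitem[BB10]{BB10} R.~Berman and S.~Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. \textbf{181} (2010).

\bibitem[BC00]{BC00} B.~Berndtsson and P.~Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000).

\bibitem[CZ19]{CZ19} J.~Chu and B.~Zhou, \emph{Optimal regularity of plurisubharmonic envelopes on compact Hermitian manifolds}, Sci. China Math. \textbf{62} (2019), arXiv:1702.05230.

\bibitem[Dem82]{Dem82} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{15} (1982).

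\bibitem[Dem00]{Dem00} J.-P.~Demailly, \emph{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, in Complex Analysis and Geometry, Progr. Math. \textbf{188}, Birkh\"auser, 2000.

\bibitem[DF83]{DF83} H.~Donnelly and C.~Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983).

\bibitem[HW21]{HW21} H.~Hedenmalm and A.~Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. \textbf{227} (2021).

\bibitem[HSY92]{HSY92} B.~Hunt, T.~Sauer and J.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem[Ioo25]{Ioo25} L.~Ioos, \emph{Partial Bergman kernels and determinantal point processes on K\"ahler manifolds}, arXiv:2511.20539.

\bibitem[LS18]{LS18} T.~Lebl\'e and S.~Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. \textbf{28} (2018).

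\bibitem[Li26]{Li26} Z.~Li, \emph{A Hadamard formula for equilibrium envelopes under parallel deformation}, arXiv:2607.17187.

\bibitem[MM07]{MM07} X.~Ma and G.~Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progr. Math. \textbf{254}, Birkh\"auser, 2007.

\bibitem[Mac75]{Mac75} O.~Macchi, \emph{The coincidence approach to stochastic point processes}, Adv. Appl. Probab. \textbf{7} (1975).

\bibitem[Mol26]{Mol26} L.~D.~Molag, \emph{A pluricomplex error-function kernel at the edge of polynomial Bergman kernels}, arXiv:2604.04661.

\bibitem[RV07]{RV07} B.~Rider and B.~Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).

\bibitem[Wid69]{Wid69} H.~Widom, \emph{Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. \textbf{3} (1969).

\end{thebibliography}

\end{document}
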